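\documentclass[11pt]{amsproc}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title{Kontsevich's Conjecture for Calabi--Yau Hypersurfaces, and a Projective Counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\oc}{\mathcal{OC}}
\newcommand{\co}{\mathcal{CO}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ainf}{A_\infty}
\newcommand{\lra}{\longrightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
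\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Kontsevich conjectured that the quantum cohomology of a compact symplectic manifold is the Hochschild cohomology of its Fukaya category. Working with the relative Fukaya category, we prove this for every smooth anticanonical hypersurface of dimension at least three in a Fano manifold with very ample anticanonical bundle. No mirror is used or assumed to exist. The proof resolves the diagonal bimodule by playing the monodromy of a Lefschetz pencil against the nilpotence of the Kodaira--Spencer class. We also show that the conjecture fails for some smooth projective varieties: on a fake projective plane, every object of the Fukaya category of embedded oriented Lagrangians is zero.
\end{abstract}

\maketitle

\section{Introduction}

Kontsevich \cite{Kon} predicted that the Fukaya category $\F(X)$ of a compact symplectic manifold remembers its quantum cohomology. In present-day terms, the {\bf closed-open map}
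\begin{equation}\label{comap}
\co: QH^*(X)\lra \HH^*(\F(X))
\end{equation}
should be an isomorphism of rings. This is the step which lets one pass from categories to curve counts in mirror symmetry. It also says that all first-order deformations of $\F(X)$ come from the cohomology of $X$.

Ganatra \cite{Gan1} proved the analogous statement for Liouville manifolds, under a hypothesis introduced by Abouzaid \cite{Abo}. In the compact case the hypothesis reads as follows.

\begin{defn}
A compact symplectic manifold $X^{2n}$ is {\bf non-degenerate} if the unit lies in the image of the open-closed map $\oc:\HH_{*-n}(\F(X))\to QH^*(X)$.
\end{defn}

Non-degeneracy again implies that (\ref{comap}) is an isomorphism \cite{GPeS,Gan2,AFOOO}, and the difficulty is to verify it. Weinstein manifolds are now known to be non-degenerate \cite{CDGG,GPaS}. For compact manifolds there is no comparable result; the recent paper \cite{HH} records as unknown both whether (\ref{comap}) is always an isomorphism and whether $\F(X)$ is always non-trivial. For Calabi--Yau manifolds, the setting of the original conjecture, the verifications known to us pass through a proof of homological mirror symmetry \cite{Sei3,She1,SS,GHHPS,HK}. They therefore need a mirror. See \cite{BH} for recent work on toric degenerations.

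Our first theorem needs none. In it, $\F(X)$ is the Fukaya category of $X$ relative to a divisor \cite{Sei1,PS1}, over $\C((q))$ and with bounding cochains allowed.

\begin{thm}\label{main}
Let $Y$ be a smooth complex Fano variety of dimension $n+1\geq 4$ with $-K_Y$ very ample. Let $X\subset Y$ be a smooth anticanonical hypersurface, with K\"ahler class $c_1(Y)|_X$. Choose a Lefschetz pencil through $X$, and form $\F(X)$ relative to its base locus. Then $X$ is non-degenerate, $\F(X)$ is homologically smooth and split-generated by the vanishing cycles, and the maps
\begin{equation}\label{twomaps}
\HH_{*-n}(\F(X))\stackrel{\oc}{\lra}QH^*(X)\stackrel{\co}{\lra}\HH^*(\F(X))
\end{equation}
are isomorphisms.
\end{thm}

This covers every Calabi--Yau manifold of dimension at least three which is a general complete intersection of very ample divisors in a smooth projective variety, polarized by any one of those divisors. Examples are the threefold linear sections of $\mathrm{Gr}(2,7)$ and $\mathrm{Gr}(3,6)$. As a consequence, the Fukaya category determines the quantum connection in all these cases (Corollary \ref{vshs}).

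The Fano variety enters only through a relation in the symplectic mapping class group. If $D\subset X$ is a smooth ample divisor, one full rotation of the normal bundle of $D$ defines a compactly supported symplectomorphism $\delta$ of $X\setminus D$, the {\bf boundary twist}. We deduce Theorem \ref{main} from the following.

\begin{thm}\label{relation}
Let $X$ be a simply connected smooth projective variety of dimension $n\geq 3$ with trivial canonical bundle, and let $D$ be a smooth very ample divisor. Suppose that, for some $k,m\geq 1$ and some Lagrangian spheres $V_i\subset X\setminus D$, there is a compactly supported symplectic isotopy
\begin{equation}\label{rel}
\tau_{V_1}\cdots\tau_{V_m}\simeq\delta^k ,
\end{equation}
where $\tau_{V_i}$ is the Dehn twist. Then the $V_i$ span a homologically smooth subcategory which split-generates $\F(X)$, and the maps (\ref{twomaps}) are isomorphisms.
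\end{thm}

One might hope that projectivity alone is enough for Kontsevich's conjecture. Our second result shows that it is not. A {\bf fake projective plane} is a smooth projective surface, other than $\C\PP^2$, with the Betti numbers of $\C\PP^2$. The first was found by Mumford \cite{Mum}. Here we use the $\Z/2$-graded Fukaya category of \cite{FOOO,AFOOO} over the complex Novikov field. Its objects are embedded oriented relatively spin Lagrangians, with flat line bundles and weak bounding cochains.

\begin{thm}\label{fake}
Let $X$ be a fake projective plane with any K\"ahler form. For every bulk deformation, every object of $\F(X)$ is zero. Hence $\HH^*(\F(X))=0$, whereas $QH^*(X)$ has rank three.
\end{thm}

For generic irrational forms on the four-torus or a K3 surface, it follows from \cite{AbSm,EV} that there are no embedded graded Lagrangians. In Theorem \ref{fake} the symplectic class can be taken to be the canonical class, and no $\Z$-grading is imposed.

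\begin{rem}
We do not settle the conjecture for all projective Calabi--Yau manifolds, nor for the other K\"ahler classes of the manifolds in Theorem \ref{main}. Theorem \ref{fake} concerns the category just described. It says nothing about enlargements by immersed or non-orientable Lagrangians.
\end{rem}

Here is the idea behind Theorem \ref{relation}. By Ganatra's automatic generation theorem \cite{Gan2}, it is enough to prove that the category of the $V_i$ is smooth over $\C((q))$. This category is the generic fiber of a family $\B_q$ over $\C[[q]]$, whose special fiber lies in the exact Fukaya category of $X\setminus D$. Let
\begin{equation}
\kappa=[\partial_q\mu]\in\HH^2(\B_q)
\end{equation}
be the {\bf Kodaira--Spencer class} of the family, viewed as an endomorphism of the diagonal bimodule. At $q=0$, we use the relation (\ref{rel}) and symplectic cohomology to show that the cone of $\kappa$ is a perfect bimodule. A degree argument carries this over to the whole family. On the other hand, $q\kappa=\co([D])$ is nilpotent. Once $q$ is inverted, the diagonal is therefore a summand of an iterated extension of perfect bimodules.

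The use of a positive relation among Dehn twists to prove split-generation is due to Seidel \cite{Sei3}. Seidel has also studied in depth the $q$-dependence of the category of vanishing cycles of an anticanonical pencil \cite{Sei4,Sei5}. Split-generation by itself does not control (\ref{comap}). The closest precedent which does is Smith's work \cite[\S 3]{Smi} on summands of monotone Fukaya categories, based on the exact triangle of Wehrheim and Woodward \cite{WW} in $X\times X$. That triangle and its later forms \cite{MW,Zha} are established under monotonicity or exactness assumptions, which exclude compact Calabi--Yau manifolds. Our argument uses exact triangles only in $X\setminus D$. Perutz and Sheridan \cite{PS0} used the Kodaira--Spencer class to deduce generation from a smooth mirror; here it supplies the smoothness.

\subsection{Contents of paper}

Section \ref{algebra} proves an algebraic criterion for the generic fiber of a family of $\ainf$ categories to be smooth. Section \ref{relative} states the results on relative Fukaya categories that we use. Section \ref{firstorder} identifies the reduction of $\kappa$ with a class in symplectic cohomology, and Section \ref{twists} does the same for the natural transformation attached to (\ref{rel}). Theorems \ref{main} and \ref{relation} are proved in Section \ref{proofs}. Section \ref{fakesection}, which is independent of the others, proves Theorem \ref{fake}.

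\subsection*{Conventions}

We write $R=\C[[q]]$ and $\K=\C((q))$, with $q$ in degree zero. Outside Section \ref{fakesection}, all categories are $\Z$-graded. Bimodules and closed-open maps follow \cite{Gan1}. Exact Fukaya categories and Dehn twists follow \cite{Sei2}; in particular Lagrangian spheres are framed. Hamiltonian vector fields satisfy $\omega(\cdot,X_H)=dH$, and the input of a Floer cylinder is at $s=+\infty$.

\section{Algebraic preliminaries}\label{algebra}

\subsection{Perfect bimodules}

Let the ground ring be $\C$, $R$ or $\K$. Call an uncurved, cohomologically unital $\ainf$ category $\B$ {\bf finite} if it has finitely many objects and its morphism complexes are free of finite rank. We work in the triangulated category of $\B$-bimodules which are free over the ground ring. We write $P\otimes Q$ for the tensor product over $\B$. Its unit is the diagonal bimodule $\Delta$, and
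\begin{equation}
\HH^d(\B)=\Hom(\Delta,\Delta[d]).
\end{equation}
See \cite[\S 2]{Gan1}. A class $u\in\HH^d(\B)$ of even degree acts on any bimodule by $u_P=u\otimes\id_P:P\to P[d]$. This action is multiplicative in $u$ and natural in $P$.

\begin{defn}
A bimodule is {\bf perfect} if it is split-generated by the products $\Y^l_A\boxtimes\Y^r_B$ of Yoneda modules, and $\B$ is {\bf smooth} if $\Delta$ is perfect. A bimodule $P$ is {\bf admissible} if the modules $P(A,-)$ and $P(-,A)$ are perfect for every object $A$.
\end{defn}

\begin{lem}\label{admissible}
Let $\B$ be finite. Admissible bimodules include $\Delta$ and the perfect bimodules, and they are closed under cones and tensor products. The tensor product of a perfect bimodule and an admissible one, in either order, is perfect.
\end{lem}

\begin{proof}
The one-sided restrictions of $\Delta$ are Yoneda modules. Those of $\Y^l_A\boxtimes\Y^r_B$ are Yoneda modules tensored with finite complexes. Closure under cones is clear. If $P$ is admissible, then $\Y^r_B\otimes P\simeq P(B,-)$ is perfect, so tensoring with $P$ preserves perfect right modules. The same holds on the left, which gives closure under tensor products. Finally,
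\[
(\Y^l_A\boxtimes\Y^r_B)\otimes P\simeq\Y^l_A\boxtimes P(B,-)
\]
is perfect, and similarly in the other order.
\end{proof}

\begin{lem}\label{summand}
Let $\sigma:\Delta\to T$ be a morphism with perfect cone, and let $P$ be admissible. If the morphism
\begin{equation}\label{sigmaN}
\sigma^{\otimes N}\otimes\id_P:P\lra T^{\otimes N}\otimes P
\end{equation}
vanishes for some $N$, then $P$ is perfect.
\end{lem}

\begin{proof}
By Lemma \ref{admissible}, $T$ is admissible. By the octahedral axiom, the cone of (\ref{sigmaN}) is an iterated extension of the bimodules $\Cone(\sigma)\otimes T^{\otimes j}\otimes P$ for $0\leq j<N$. These are perfect, by Lemma \ref{admissible}. If (\ref{sigmaN}) is zero, then $P[1]$ is a summand of its cone.
\end{proof}

\subsection{A criterion for smoothness}

\begin{prop}\label{criterion}
Let $\B_q$ be a finite $\ainf$ category over $R$, with special fiber $\B_0=\B_q/q$ and generic fiber $\B_\K=\B_q\otimes_R\K$. Let $\sigma:\Delta\to T$ be a morphism of $\B_q$-bimodules with perfect cone, and let $\kappa\in\HH^2(\B_q)$. Denote reduction modulo $q$ by a subscript $0$. Suppose that:
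\begin{enumerate}
\item $T_0\simeq\Delta[d]$ for some even $d>0$, so that $\sigma_0$ is a class in $\HH^d(\B_0)$;
\item some power of $\sigma_0$ lies in the ideal of $\HH^*(\B_0)$ generated by $\kappa_0$;
\item the image of $\kappa$ in $\HH^*(\B_\K)$ is nilpotent.
\end{enumerate}
Then $\B_\K$ is smooth.
\end{prop}

\begin{proof}
Define an admissible bimodule $P$ by the exact triangle
\begin{equation}\label{Ptriangle}
\Delta[-2]\stackrel{\kappa}{\lra}\Delta\stackrel{i}{\lra}P\stackrel{p}{\lra}\Delta[-1].
\end{equation}

{\it Step 1: $P_0$ is perfect.} Consecutive maps in a triangle compose to zero. Naturality therefore gives $\kappa_P\circ i=0$ and $p\circ\kappa_P=0$, where shifts are suppressed. By the first equation, $\kappa_P=g\circ p$ for some $g$. By the second,
\[
\kappa_P^2=g\circ p\circ\kappa_P=0.
\]
In particular $\kappa_0^2$ acts by zero on $P_0$. By (2) and the commutativity of Hochschild cohomology, so does a power of $\sigma_0$. Lemma \ref{summand}, applied over $\C$, shows that $P_0$ is perfect.

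{\it Step 2: $P$ is perfect.} Since $P_0$ is perfect and has finite-dimensional cohomology, $\Hom(P_0,P_0[j])$ vanishes for all but finitely many $j$. Choose $N$ with
\begin{equation}\label{vanish}
\Hom(P_0,P_0[Nd])=0.
\end{equation}
The bimodules $P$ and $Q=T^{\otimes N}\otimes P$ are admissible. Their underlying complexes are thus homotopy equivalent to finite-rank free complexes, and we transfer the bimodule structures to these. Let $\mathcal H$ be the complex of bimodule pre-morphisms from $P$ to $Q$. In each degree it is a product of copies of $R$, so it is torsion-free and $q$-adically complete. Its reduction is the complex of pre-morphisms from $P_0$ to $Q_0$. By (1) we have $Q_0\simeq P_0[Nd]$, so $H^0(\mathcal H/q)=0$ by (\ref{vanish}).

Let $x_0\in\mathcal H^0$ be a cocycle. We can write $x_0=\partial y_0+qx_1$, and $x_1$ is a cocycle because $\mathcal H$ is torsion-free. Repeating this gives $x_0=\partial(\sum_j q^jy_j)$. Hence $\Hom(P,Q)=0$, and $P$ is perfect by Lemma \ref{summand}.

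{\it Step 3: the generic fiber.} Choose $e$ with $\kappa^e=0$ over $\K$. The cone of $\kappa^e$ is an iterated extension of $e$ shifts of $P\otimes_R\K$, so it is perfect. It contains the diagonal of $\B_\K$ as a summand.
\end{proof}

\begin{rem}
The commutative model is a degenerating family of varieties with smooth total space. There $\kappa_0$ is the Eisenbud operator of the special fiber, and its cone is the derived restriction of the diagonal of the total space.
\end{rem}

\section{The relative Fukaya category}\label{relative}

\subsection{Geometric setup}

From here until Section \ref{proofs}, $X$ and $D$ are as in Theorem \ref{relation}, and $\omega$ is a K\"ahler form Poincar\'e dual to $D$. All gradings come from a holomorphic volume form on $X$.

By the Lefschetz hyperplane theorem, $D$ is connected and simply connected. Identify a neighborhood of $D$ with a standard symplectic disc bundle, with fiber coordinate $\xi$, and set $r=1-\pi|\xi|^2$. The Hamiltonian flow of $r$ rotates the fibers with period one. On $X\setminus D$ we choose a primitive $\lambda$ of $\omega$ which near $D$ is $r$ times a connection form, so that $\lambda(X_r)=r$. If $v:S\to X$ is a map from a compact surface whose boundary avoids $D$, then
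\begin{equation}\label{stokes}
\int_Sv^*\omega=v\cdot D+\int_{\partial S}v^*\lambda .
\end{equation}

Let $h(r)$ vanish outside a thin neighborhood of $D$, with $h'=1$ near $D$. Let $\phi_h$ be its time-one map. The boundary twist is
\begin{equation}
\delta=\phi_h^{-1}.
\end{equation}
Its compactly supported isotopy class in $X\setminus D$ is independent of $h$, so we may assume that $h$ vanishes near the $V_i$. Since $H^1_c(X\setminus D;\R)=0$, the isotopy (\ref{rel}) is generated by a compactly supported Hamiltonian.

We write $\{r<c\}$ for the complement in $X$ of $\{r\geq c\}$, and similarly $\{r\leq c\}$. Fix $r_0<r_1<1$, with $r_0$ close to $1$, such that $h'=1$ on $\{r\geq r_0\}$ and such that $\{r<r_0\}$ contains the $V_i$ and the support of (\ref{rel}). Then
\begin{equation}
M=\{r\leq r_1\}
\end{equation}
is a Liouville domain. Let $\F(M)$ be its Fukaya category of closed exact graded spin Lagrangians.

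\subsection{Results used}

The {\bf relative Fukaya category} of \cite{PS1} is a curved $R$-linear deformation of $\F(M)$, with structure maps
\begin{equation}
\mu=\mu_0+q\mu_1+q^2\mu_2+\cdots.
\end{equation}
Here $\mu_0$ is the $\ainf$ structure of $\F(M)$, and $\mu_j$ counts perturbed holomorphic polygons having intersection number $j$ with $D$. The construction uses an auxiliary system of divisors to stabilize domains. We take it to consist of $D$ and finitely many nearby members of $|D|$, all disjoint from $M$.

The category $\F(X)$ is obtained by equipping objects with bounding cochains divisible by $q$, and then tensoring with $\K$. We use the following two results about it.

\begin{thm}[\cite{PS2,GS}; see also \cite{PS0,GPeS}]\label{ks}
The map $\co:QH^*(X;\K)\to\HH^*(\F(X))$ is a homomorphism of graded rings. It takes $[D]$ to the class of $q\partial_q\mu$.
\end{thm}

\begin{thm}[Automatic generation \cite{Gan2}; see also \cite{GPeS}]\label{automatic}
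Suppose that a full subcategory of $\F(X)$ is smooth and contains a non-zero object. Then it split-generates $\F(X)$, and the maps (\ref{twomaps}) are isomorphisms.
\end{thm}

The structural properties of open-closed maps on which Theorem \ref{automatic} rests are established for the relative Fukaya category in \cite{PS2,GS}.

\begin{lem}\label{family}
The full subcategory $\B_0\subset\F(M)$ with objects $V_1,\dots,V_m$ is the special fiber of a finite category $\B_q$ over $R$. Its generic fiber is a full subcategory of $\F(X)$ with non-zero objects. There is a class $\kappa\in\HH^2(\B_q)$ which is nilpotent over $\K$ and has reduction $\kappa_0=[\mu_1]$.
\end{lem}

\begin{proof}
The obstructions to constructing a bounding cochain $b$ on $V_i$, order by order in $q$, lie in $H^2(S^n)=0$. Choose such cochains, and let $\B_q$ be the resulting uncurved category, with structure maps $\mu^b$. The endomorphism complex of $V_i$ has a minimal model with generators in degrees $0$ and $n$. Its differential vanishes, so $V_i$ remains non-zero over $\K$.

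Differentiating the $\ainf$ equations shows that $\partial_q\mu^b$ is a Hochschild cocycle. Let $\kappa$ be its class. At $q=0$ this cocycle is $\mu_1$ plus the Hochschild coboundary of the linear term of $b$, so $\kappa_0=[\mu_1]$. The graded ring $QH^*(X;\K)$ vanishes above degree $2n$. Theorem \ref{ks} therefore gives $(q\kappa)^{n+1}=0$ over $\K$.
\end{proof}

\section{The first-order deformation}\label{firstorder}

In this section we show that $[\mu_1]$ comes from a class $\beta\in SH^2(M)$, the {\bf Borman--Sheridan class}. The idea goes back to \cite{Sei1}. A proof is sketched in \cite[\S 6]{She2}, and closely related statements appear in \cite{Ton,PoSe,BES,Rab}. We give the argument in the form needed here.

\subsection{Closed-open maps for $M$}

For non-integral $a>0$, let $HF^*(a)$ be the Floer cohomology of $M$ for a Hamiltonian $H$ equal to $ar$ plus a constant on $\{r\geq r_0\}$. Symplectic cohomology is the direct limit of these groups. There is a ring homomorphism
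\begin{equation}\label{coM}
\co_M:SH^*(M)\lra\HH^*(\B_0),
\end{equation}
constructed as in \cite[\S\S 5.4--5.5]{Gan1}. It counts discs with one interior input, any number of boundary inputs, and one boundary output.

On $\{r\geq r_0\}$ we take the inhomogeneous term for these discs to be $X_H\otimes\alpha$. Here $\alpha$ is a closed one-form on the domain, equal to $dt$ near the interior puncture and zero on the strip-like ends. It need not vanish along the boundary, because the Lagrangians do not reach this region.

\subsection{Intersection numbers}

Fix $1<a<2$, and extend $H$ to $X$ by the same formula. Because $r_0$ is close to $1$, we can choose $H$ so that
\begin{equation}\label{small}
0\leq H<1\quad\text{on }X.
\end{equation}
Its one-periodic orbits are non-degenerate orbits in $\{r<r_0\}$, together with the Morse--Bott family of constant orbits in $D$.

We use tame almost complex structures on $X$ which preserve $D$ and are of contact type near $\partial M$. Since $X_H$ vanishes along $D$, a solution of Floer's equation which is not contained in $D$ meets it positively.

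\begin{lem}\label{intersection}
Let $v$ be a finite-energy solution in $X$, defined on a cylinder or a punctured disc, with $\alpha$ closed. Suppose that its boundary and asymptotics lie in $\{r<r_0\}$, with the possible exception of one cylindrical input which converges to a point of $D$.
\begin{enumerate}
\item If there is no such input, then $v\cdot D\geq0$, and equality forces $v$ to lie in $M$.
\item If there is such an input, then $v\cdot D\geq a$, where $v$ is extended continuously over the puncture.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\epsilon=0$ in the first case and $\epsilon=1$ in the second. Choose a regular value $c$ of $r\circ v$ slightly below $r_1$, and put $S=v^{-1}\{r\geq c\}$. As $\alpha$ is closed, we may drop the additive constant and take $H=ar=\lambda(X_H)$ on this region. By (\ref{stokes}) and Stokes' theorem, the energy of $v|_S$ is
\begin{equation}
\int_S v^*\omega-d(v^*H)\wedge\alpha
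=v\cdot D-\epsilon a+\int_{\partial S}\lambda(dv-X_H\otimes\alpha).
\end{equation}
The term $-\epsilon a$ comes from the puncture, where $H=a$. The boundary integral is non-positive, by the contact type condition, as in \cite[Lemma 7.2]{AbSe}. Hence $v\cdot D\geq\epsilon a$.

If $\epsilon=0$ and $v\cdot D=0$, then the energy vanishes. So $r\circ v$ is locally constant on $S$, which is only possible if $S$ is empty.
\end{proof}

\subsection{The class $\beta$}

Give $\C$ the cylindrical coordinates $e^{-2\pi(s+it)}$. Let $\chi(s)$ be non-increasing, equal to $1$ for $s\ll0$ and to $0$ for $s\gg0$. Consider solutions $u:\C\to X$ of
\begin{equation}\label{thimble}
(du-X_H\otimes\chi\,dt)^{0,1}=0,\qquad u(0)\in D,\qquad u\cdot D=1,
\end{equation}
whose output is an orbit in $M$. Let $\beta$ be the count of rigid solutions. The volume form extends over $D$ without zeros or poles, and the constraint at the origin has codimension two. Thus $\beta$ has degree two.

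\begin{prop}\label{bs}
The cochain $\beta$ is a cocycle, and $\co_M(\beta)=\pm[\mu_1]$ in $\HH^2(\B_0)$.
\end{prop}

\begin{proof}
Besides (\ref{thimble}), consider the following parametrized problem. The domain is a disc with boundary punctures and one interior marked point. The map takes values in $X$, has intersection number one with $D$, and sends the marked point to $D$. The equation depends on a parameter $\ell\in[0,\infty)$. For $\ell=0$ there is no Hamiltonian term on $\{r\geq r_0\}$. For large $\ell$ the equation is obtained by gluing (\ref{thimble}) to the equation for $\co_M$ along a neck of length $\ell$. The data are chosen consistently over the compactified spaces of discs, as for $\co_M$. In both problems (\ref{stokes}) bounds the energy. We examine the possible limits.

{\it There is no breaking along $D$.} Suppose there were, and cut the limit at the break in $D$ which is closest to the output. The part on the side of the marked point consists of a plane, cylinders and spheres. It closes up to a class with some intersection number $e\in\Z$, which is also its area. Since $H\geq0$ and $\chi'\leq0$, its energy is at most $e+H|_D$. By (\ref{small}), $e\geq0$. The first component on the other side of the cut contributes at least $a$, by Lemma \ref{intersection}(2). All remaining components contribute non-negatively. The total is at least $a>1$, a contradiction.

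{\it There are no sphere bubbles in dimension at most one.} A non-constant sphere has intersection number with $D$ equal to its area, hence at least one. So there is at most one such sphere, it is simple, and the other non-constant components lie in $M$ by Lemma \ref{intersection}(1). The sphere is therefore not contained in $D$, and it carries the marked point. Such configurations can be made regular by perturbing the data away from $D$. They have codimension two.

{\it There are no unstable disc bubbles.} In the absence of spheres, the component carrying the marked point accounts for the whole intersection number. An unstable disc bubble would have intersection number zero. By (\ref{stokes}) and exactness of the Lagrangians, it would have zero area.

In the remaining limits, one component carries the marked point and all the others lie in $M$. For (\ref{thimble}), this says that $\beta$ is a cocycle. For the parametrized problem, the end $\ell=\infty$ contributes $\co_M(\beta)$, and the splitting off of strips and discs contributes a Hochschild coboundary. Hence $\co_M(\beta)$ is cohomologous, up to the overall orientation convention, to the count at $\ell=0$.

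That count is $\mu_1$, except that \cite{PS1} also marks the intersection point with each auxiliary divisor and lets the data depend on these points. Add these marked points, and interpolate between the two choices of data, keeping $D$ almost complex. The analysis above still applies. In particular the extra points cannot move onto a component of intersection number zero, since such a component lies in $M$. So the interpolation changes the count by a coboundary. When the data do not depend on the extra points, forgetting them has degree one, because each auxiliary divisor is homologous to $D$.
\end{proof}

\begin{prop}\label{ideal}
Every element of $SH^*(M)$ of sufficiently large degree is a multiple of $\beta$.
\end{prop}

\begin{proof}
We use \cite[Theorem 1.1]{GP}. The filtration by winding number around $D$ gives a multiplicative spectral sequence converging to $SH^*(M)$. Its first page is the graded ring
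\begin{equation}\label{e1}
H^*(M)\oplus\bigoplus_{j\geq1}H^*(\partial M)\,t^j,\qquad\deg t=2 .
\end{equation}
The identification is the low energy log PSS map. It sends $t$ to the count of those solutions of (\ref{thimble}) whose output has winding number one. Thus $t$ is the leading term of the cocycle $\beta$.

Multiplication by $t$ is therefore a map of spectral sequences, and it is bijective on (\ref{e1}) in large degrees. A differential which lowers $j$ by $p$ raises the degree of the cohomological factor by $2p+1$, so the spectral sequence stops after finitely many pages. It follows that multiplication by $t$ is bijective in large degrees on the last page. The filtration is finite in each degree, so the same holds for multiplication by $\beta$ on $SH^*(M)$.
\end{proof}

\section{Dehn twists and the boundary twist}\label{twists}

Everything in this section takes place in the exact manifold $M$. A compactly supported symplectomorphism is given the grading which is trivial near $\partial M$.

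For such a symplectomorphism $\psi$, let $HF^*(\psi,a)$ be its fixed point Floer cohomology, with a Hamiltonian of slope $a$ at the boundary. In the definition of $\co_M$, replace maps to $M$ by sections of the fibration with monodromy $\psi$ around the interior puncture. This gives the twisted closed-open map (compare \cite{Sei4})
\begin{equation}
\co_\psi:HF^*(\psi,a)\lra H^*\big(\mathrm{Nat}(\id,\psi)\big),
\end{equation}
whose target consists of $\ainf$ natural transformations between functors on $\F(M)$. It is compatible with compactly supported Hamiltonian isotopies of $\psi$. It takes pair-of-pants products to compositions of natural transformations. The homotopy for the latter property is the one in \cite[\S 5.5]{Gan1}, using discs with two interior punctures.

For a Lagrangian sphere $V$, let
\begin{equation}
T_V(L)=\Cone\big(\hom(V,L)\otimes V\stackrel{\mathrm{ev}}{\lra}L\big)
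\end{equation}
be the algebraic twist functor, and let $\sigma_V:\id\to T_V$ be the natural inclusion. The next lemma is Seidel's exact triangle in functorial form; compare \cite{WW,MW,Zha}. We need to keep track of the map as well as the functor.

\begin{lem}\label{triangle}
For small $\varepsilon>0$ there are a class $z_V\in HF^0(\tau_V,\varepsilon)$ and a quasi-isomorphism of functors $T_V\to\tau_V$ whose composition with $\sigma_V$ is $\co_{\tau_V}(z_V)$.
\end{lem}

\begin{proof}
Let $z_V$ count sections of the standard Lefschetz fibration over the plane, with fiber $M$ and single vanishing cycle $V$. By gluing, $\co_{\tau_V}(z_V)$ is represented by a natural transformation $c=(c^0,c^1,\dots)$ which counts sections over discs, with the critical value at the interior marked point. In particular, $c^0_L\in CF^0(L,\tau_VL)$ is the cocycle of \cite[\S 17]{Sei2}.

Since $\tau_VV=V[1-n]$, we can choose Floer data for which
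\begin{equation}\label{nodegree}
CF^j(V,\tau_VV)=0\qquad\text{for }j\leq0 .
\end{equation}
Then $c^0_V=0$. Evaluate the cocycle equation for $c$ on strings $(x_d,\dots,x_1,x)$ in which $x$ has source $V$. The terms in which $x$ is not an argument of $c$, directly or through a product, make up $c\circ\mathrm{ev}$, apart from one term involving $c^0_V$. The other terms form the coboundary of
\begin{equation}\label{homotopy}
(x_d,\dots,x_1)\longmapsto\big(x\mapsto\pm c^{d+1}(x_d,\dots,x_1,x)\big).
\end{equation}
So (\ref{homotopy}) is a null-homotopy of $c\circ\mathrm{ev}$. It extends $c$ to a natural transformation $T_V\to\tau_V$.

On an object $L$, this extension consists of $c^0_L$ and the map
\[
c^1:CF^*(V,L)\lra CF^{*-1}(V,\tau_VL).
\]
The latter counts sections over a strip as the critical value travels from the boundary labeled $L$ to the boundary labeled $V$. This is the homotopy used in \cite[\S 17]{Sei2}. The way the family is degenerated at the second boundary is immaterial, since two choices differ by a count in $CF^{-1}(V,\tau_VV)$, which vanishes by (\ref{nodegree}). By \cite[Theorem 17.16]{Sei2}, the cocycle and the homotopy together give a quasi-isomorphism $T_V(L)\to\tau_VL$.
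\end{proof}

The functor $T_{V_1}\cdots T_{V_m}$ preserves twisted complexes over $\B_0$. Let $T_0$ be the corresponding $\B_0$-bimodule, and let $\sigma_0:\Delta\to T_0$ be the product of the $\sigma_{V_i}$.

\begin{prop}\label{monodromy}
Assume (\ref{rel}). Then there are a class $z\in SH^{2k}(M)$ and an isomorphism $T_0\simeq\Delta[2k]$ which takes $\sigma_0$ to $\co_M(z)$.
\end{prop}

\begin{proof}
Take $m\varepsilon<1$, and form the product
\begin{equation}
z'=z_{V_1}\cdots z_{V_m}\in HF^0(\tau_{V_1}\cdots\tau_{V_m},m\varepsilon)\cong HF^0(\delta^k,m\varepsilon).
\end{equation}
The isomorphism comes from (\ref{rel}). That isotopy respects gradings, because it is constant near $\partial M$. By Lemma \ref{triangle} and multiplicativity, there is a quasi-isomorphism $T_{V_1}\cdots T_{V_m}\simeq\delta^k$ which takes the product of the $\sigma_{V_i}$ to $\co_{\delta^k}(z')$.

The map $\delta=\phi_h^{-1}$ has a second grading, obtained by following the Hamiltonian flow from the identity. Near $D$ this flow turns the normal direction once. The volume form is regular and non-zero along $D$, so its phase makes one full turn. The two gradings therefore differ by a shift of two:
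\begin{equation}
\delta=\phi_h^{-1}[2].
\end{equation}
The sign can be read off from the simple Reeb orbits. Their lowest degree is $2$ in the Hamiltonian grading, by (\ref{e1}), and $0$ in the grading which is trivial at the boundary.

Untwisting by the flow of $kh$ now gives
\begin{equation}
HF^0(\delta^k,m\varepsilon)\cong HF^{2k}(k+m\varepsilon).
\end{equation}
Let $z$ be the image of $z'$ in $SH^{2k}(M)$. The same untwisting turns a section over a punctured disc with monodromy $\delta^k$ into a map to $M$ with the additional inhomogeneous term $X_{kh}\otimes\alpha$. It does not change the boundary conditions, because $h$ vanishes near the $V_i$. Hence on $\B_0$ the functor $\delta^k$ is the shift $[2k]$, and $\co_{\delta^k}(z')=\co_M(z)$.
\end{proof}

\section{Non-degeneracy and its consequences}\label{proofs}

\begin{proof}[Proof of Theorem \ref{relation}]
Let $\B_q$ and $\kappa$ be as in Lemma \ref{family}. The algebraic twists make sense over $R$. Namely, let $T$ be the tensor product of the bimodules
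\begin{equation}
\Cone\big(\Y^l_{V_i}\boxtimes\Y^r_{V_i}\lra\Delta\big),\qquad i=1,\dots,m,
\end{equation}
in the order corresponding to $T_{V_1}\cdots T_{V_m}$, and let $\sigma:\Delta\to T$ be the product of the inclusions. The cone of $\sigma$ is perfect, by the octahedral axiom and Lemma \ref{admissible}. The reduction of $\sigma$ is the morphism $\sigma_0$ of Section \ref{twists}.

We check the hypotheses of Proposition \ref{criterion}. Condition (1) holds with $d=2k$, by Proposition \ref{monodromy}. The class $z$ has positive degree, so Proposition \ref{ideal} gives $z^N=\beta w$ for some $N$ and some $w\in SH^*(M)$. By Proposition \ref{bs} and Lemma \ref{family},
\begin{equation}
\sigma_0^N=\co_M(z^N)=\pm\kappa_0\cdot\co_M(w).
\end{equation}
This is (2). Condition (3) is part of Lemma \ref{family}.

Hence $\B_\K$ is smooth. Its objects are non-zero, so Theorem \ref{automatic} applies.
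\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A general pencil in $|-K_Y|$ through $X$ is Lefschetz. Its base locus $D$ is a smooth very ample divisor in $X$. The canonical bundle of $X$ is trivial by adjunction. Fano manifolds are simply connected, so $X$ is simply connected by the Lefschetz hyperplane theorem.

Blowing up $D$ gives a Lefschetz fibration $\pi:Z\to\PP^1$. The exceptional divisor is $D\times\PP^1$, with normal bundle $N_{D/X}\boxtimes\mathcal O(-1)$. The twist by $\mathcal O(-1)$ gives the standard monodromy relation of a Lefschetz pencil (see \cite{AuSm}),
\begin{equation}
\tau_{V_1}\cdots\tau_{V_m}\simeq\delta ,
\end{equation}
where $V_1,\dots,V_m$ is a distinguished basis of vanishing cycles.

It remains to see that $m\geq1$. Otherwise the middle cohomology of the fibers would form a polarized variation of Hodge structure over $\PP^1$, and such a variation is constant. But $K_Z=\pi^*\mathcal O(-1)$, so the Hodge bundle $\pi_*K_{Z/\PP^1}$ is $\mathcal O(1)$. Theorem \ref{relation} therefore applies, with $k=1$. Smoothness is Morita invariant, so it passes from $\B_\K$ to $\F(X)$.
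\end{proof}

\begin{cor}\label{vshs}
Let $X$ be as in Theorem \ref{main} or Theorem \ref{relation}. Then the quantum connection of $X$, in the direction of $[D]$, is isomorphic to the Gauss--Manin connection on the negative cyclic homology of $\B_\K$. In particular it is determined by the $\ainf$ algebra of finitely many Lagrangian spheres.
\end{cor}

\begin{proof}
The negative cyclic open-closed map intertwines the two connections, and it is an isomorphism whenever $\oc$ is \cite{GPeS,GS}. Cyclic homology and its connection are Morita invariant.
\end{proof}

\section{Fake projective planes}\label{fakesection}

Let $X$ be a fake projective plane. By Yau's theorem \cite{Yau}, $X=B/\Gamma$, where $B$ is the complex hyperbolic plane and $\Gamma\subset PU(2,1)$ is a torsion-free cocompact lattice. Since $b_2(X)=1$, Moser's argument identifies any K\"ahler form with a multiple of the invariant form $\omega$.

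We use three standard properties of $\Gamma$. It is residually finite. Every non-trivial element is loxodromic. The centralizer of such an element is infinite cyclic.

\begin{lem}\label{displace}
Let $g\in PU(2,1)$ be loxodromic. Every compact subset of $B/\langle g\rangle$ can be displaced by a compactly supported Hamiltonian isotopy.
\end{lem}

\begin{proof}
Realize $B$ as the Siegel domain
\[
\{(w_0,w_1)\in\C^2:\ u=\operatorname{Im}w_0-|w_1|^2>0\}.
\]
After conjugation, $g(w_0,w_1)=(\rho^2w_0,\rho e^{i\theta}w_1)$ with $\rho>1$. Introduce the global coordinates
\[
x=\operatorname{Re}w_0\in\R,\qquad p=u^{-1}>0,\qquad W=u^{-1/2}w_1\in\C .
\]
Up to a constant factor, $\omega$ is the differential of
\begin{equation}
d^c(-\log u)=p\,dx+2\operatorname{Im}(\overline W\,dW).
\end{equation}
In these coordinates,
\begin{equation}
g(x,p,W)=(\rho^2x,\rho^{-2}p,e^{i\theta}W).
\end{equation}
Set $\eta(p)=\exp\big(-i\theta\log p/(2\log\rho)\big)$, so that $\eta(\rho^{-2}p)=e^{i\theta}\eta(p)$. Then the function
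\[
G=\operatorname{Re}\big(\overline{\eta(p)}\,W\big)
\]
is invariant under $g$. Its Hamiltonian flow preserves $p$ and translates $W$ at a fixed non-zero speed. The derivative of $x$ along the flow is an affine function of time, so the flow is complete.

The function $|W|$ descends to the quotient. Along the flow it tends to infinity, uniformly on compact sets. Hence any compact set is displaced in finite time. Cut off $G$ away from the trajectory of that set.
\end{proof}

\begin{lem}\label{cover}
Let $C\subset\Gamma$ be the centralizer of a non-trivial element, and let $A\subset B/C$ be compact. There is a finite-index subgroup $\Gamma'\subset\Gamma$ containing $C$ such that $A$ injects into $B/\Gamma'$.
\end{lem}

\begin{proof}
Say that $C$ is the centralizer of $g$. Choose a compact set $\tilde A\subset B$ which maps onto $A$. Only finitely many $\gamma\in\Gamma\setminus C$ satisfy $\gamma\tilde A\cap\tilde A\neq\emptyset$, and for each of them the commutator $[\gamma,g]$ is non-trivial. Choose a finite quotient of $\Gamma$ in which these commutators survive. Let $\Gamma'$ be the preimage of the centralizer of the image of $g$. It contains $C$ and none of these $\gamma$.
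\end{proof}

\begin{proof}[Proof of Theorem \ref{fake}]
Let $L\subset X$ be a closed connected embedded oriented Lagrangian. Since $\int_L\omega=0$ and $b_2(X)=1$, the real homology class of $L$ vanishes. Therefore
\begin{equation}
\chi(L)=-[L]\cdot[L]=0,
\end{equation}
and $L$ is a torus. The image of $\pi_1(L)$ in $\Gamma$ is abelian, so it lies in the centralizer $C$ of a non-trivial element. Thus $L$ lifts to $B/C$, where it is displaceable by Lemma \ref{displace}.

Apply Lemma \ref{cover} to a compact neighborhood of the support of the displacing isotopy. We obtain a closed manifold $X'=B/\Gamma'$ covering $X$, and a Hamiltonian displaceable Lagrangian $L'\subset X'$ which maps diffeomorphically onto $L$.

Pull back the almost complex structure, the relative spin structure, the flat line bundle and the bulk class. The domain of a stable disc is simply connected and has connected boundary. So every stable disc in $(X,L)$ has a unique lift to $(X',L')$, with the same area and the same deformation theory. The moduli spaces for the two pairs are thereby identified, and we may use the same Kuranishi structures and perturbations for both. Hence $L$ and $L'$ have the same filtered $\ainf$ algebra.

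It follows that any weak bounding cochain $b$ on $L$ is also one on $L'$, and that
\begin{equation}
HF^*((L,b),(L,b))\cong HF^*((L',b),(L',b)).
\end{equation}
Over the Novikov field, Floer cohomology is invariant under Hamiltonian isotopy \cite{FOOO}. The right side therefore vanishes, because $L'$ is displaceable. So every object of $\F(X)$ is zero, and the Hochschild homology and cohomology of $\F(X)$ vanish.
\end{proof}

\end{document}
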